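\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}

\title{The Gaussian free field is not universal for anisotropic KPZ growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
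The Borodin--Ferrari dynamics is the basic solvable growth model in the two-dimensional anisotropic KPZ class. Started from the packed configuration, its height fluctuations converge to a Gaussian free field, and this limit was expected to be universal. We show that it is not. If the initial condition is changed by any finite, non-zero number of jumps, or if the rate of the first jump of the lowest particle is changed, the fluctuation field still converges, but the limit is not Gaussian. By modifying finitely many waiting times one can bring finitely many linearly independent averages of the limit arbitrarily close to any prescribed joint law. The reason is that the macroscopic fluctuations are created during the first steps of the evolution and are only transported afterwards.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Random surface growth in two space dimensions is modelled by the KPZ equation
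\[
\partial_t h=\tfrac12\Delta h+\langle\nabla h,Q\nabla h\rangle+\xi ,
\]
with $\xi$ a space-time white noise. Wolf \cite{W} predicted that the sign of $\det Q$ separates two universality classes. In the anisotropic one (AKPZ), where $\det Q<0$, the fluctuations should be logarithmic and resemble those of the linear equation.

Rigorous support for this picture is of two kinds. The first concerns stationary states. For $Q=\mathrm{Diag}(1,-1)$, Cannizzaro, Erhard and Toninelli proved logarithmic superdiffusivity \cite{CET1} and a Gaussian limit at weak coupling \cite{CET2}. Gaussian limits at fixed coupling are known for two related critical systems, the stochastic Burgers equation \cite{CMT} and the asymmetric exclusion process \cite{M}.

The second kind concerns curved surfaces growing out of a corner. Borodin and Ferrari \cite{BF} introduced a lattice model in the AKPZ class and proved that, along space-like surfaces, its fluctuations converge to a Gaussian free field (GFF). On grounds of universality they expected the same for any AKPZ growth model \cite[Section 1.4]{BF}. This would be the counterpart of the Tracy--Widom and Airy limits for curved interfaces in one dimension, which no finite change of the model can affect.

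The present paper shows that this expectation fails, already for the smallest possible changes of their model.
\begin{itemize}
\item In Theorem~\ref{thm:limit} we show that the fluctuation field converges for every finite perturbation of the initial condition or of the jump rates.
\item In Theorem~\ref{thm:nonGauss} we show that the limit is not Gaussian for \emph{every} non-trivial finite perturbation of the initial condition, and also in the presence of a single slow or fast bond.
\item In Theorem~\ref{thm:dense} we show that the possible limits are dense among all laws, in the sense of finite-dimensional distributions.
\end{itemize}
The perturbed models have the same limit shape as the original one. Since the fluctuations are of order one, it is no surprise that a perturbation can shift the mean. The point is that a deterministic, finite change alters the law of the centred field.

The mechanism is the following. Along a characteristic, lengths grow linearly in time, whereas the noise relaxes the surface on much shorter distances. Macroscopic modes therefore freeze, and their limit is a function of the driving noise that depends appreciably on its first few variables. Memory effects of this kind in expanding geometries have been discussed in the physics literature \cite{E}. They were also noticed in a Gaussian degeneration of the $q$-Whittaker process \cite{BCF}. The related phenomenon of slow decorrelation in one dimension is treated in \cite{CFP}. Our tool for proving the freezing, Proposition~\ref{p:moments}, is a smoothed form of \cite[Conjecture 1.4]{BF}; we do not count it among the main results.

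The perturbed models are not known to be solvable, and we compute nothing in them. Instead we show that a perturbation moves the mean of the limit but does not move its upper tail. No Gaussian law can behave in this way.

We fall short of the central open problem for this class, which is the convergence of a stationary lattice AKPZ model, at fixed asymmetry, to the stochastic heat equation. Our results neither prove nor contradict it. They show that universality, if it holds there, does not extend to the macroscopic law of a curved surface.

\subsection{The model and the main results}

The Borodin--Ferrari process consists of particles $x^a_i\in\mathbb Z$, $1\le i\le a$, which interlace: $x^a_{i}<x^{a-1}_{i}\le x^a_{i+1}$. The packed initial condition is $x^a_i(0)=i-a-1$. Each particle tries to jump one step to the right at rate one. The jump of $x^a_i$ is blocked if $x^a_i=x^{a-1}_i-1$. Otherwise it takes place and pushes the whole string $x^a_i=x^{a+1}_{i+1}=\cdots$ by one step. The height function is
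\[
h(a,b,t)=\#\{i\le a:\ x^a_i(t)\ge b-a\}.
\]
The rough part of the surface corresponds to the cone
\[
\cD=\{(a,b,t)\in\R_{>0}^3:\ (\sqrt a-\sqrt b)^2<t<(\sqrt a+\sqrt b)^2\}.
\]
Let $\HH$ be the upper half-plane. Define $\Omega:\cD\to\HH$ by $|\Omega|^2=a/t$ and $|1-\Omega|^2=b/t$. Its fibres are the rays of $\cD$, which are the characteristics. The GFF on $\HH$ has covariance
\[
\cG(z,w)=-\frac1{2\pi}\log\Big|\frac{z-w}{z-\bar w}\Big| .
\]

For $1\le i\le a\wedge b$, the \emph{site} $e=(i,a,b)$ labels the jump of $x^a_i$ to the position $b-a$. We call $i$ its \emph{layer}. Its \emph{weight} $E_e$ is the time the particle waits once this jump has become possible, unless it is pushed earlier. In the original model the weights are independent exponential variables of mean one. The sites $(j,j,j)$, $j\geq1$, are the jumps available in the packed configuration, and we call them \emph{corner sites}.

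\begin{definition}
A \emph{finite perturbation} replaces the weights in a finite set $S$ of sites by a random vector in $[0,\infty)^S$, independent of all other weights.
\end{definition}

There are two natural examples. Giving some of the exponential weights a different mean changes the rates of the corresponding jumps. Setting to zero the weights of a finite sequence of successive allowed jumps changes the initial condition to the configuration these jumps produce.

A \emph{test measure} is a measure of the form $\phi=f(\alpha,\beta,\tau)\,\mu(\dd\alpha\,\dd\beta)\,\dd\tau$, with $f\in C_c^\infty(\cD)$ and $\mu$ a finite positive measure. This includes smooth test functions. It also includes time averages at a single location, which are space-like in the sense of \cite{BF}. We write $\phi\ge0$ if $f\ge0$. With $\bar h$ the mean height in the \emph{unperturbed} model, set
\[
H_L(\phi)=\sqrt\pi\int (h-\bar h)(\lfloor L\alpha\rfloor,\lfloor L\beta\rfloor,L\tau)\,\phi(\dd\alpha\,\dd\beta\,\dd\tau).
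\]

\begin{theorem}\label{thm:limit}
For every finite perturbation and every test measure, $H_L(\phi)$ converges in probability as $L\to\infty$ to a random variable $H(\phi)$, which depends on $\phi$ only through $\Omega_*\phi$. In the unperturbed model, $H(\phi)$ is a GFF on $\HH$ tested against $\Omega_*\phi$.
\end{theorem}

The next theorem is our main result.

\begin{theorem}\label{thm:nonGauss}
Consider either of the following perturbations.
\begin{enumerate}
\item[(i)] The initial condition is obtained from the packed one by a finite, non-zero number of jumps.
\item[(ii)] The rates of finitely many jumps, including a corner jump, are all strictly increased or all strictly decreased.
\end{enumerate}
Then $H(\phi)$ is not Gaussian, for every non-zero test measure $\phi\ge0$.
\end{theorem}

The choice of centring is irrelevant here. In both cases the convergence holds in $L^2$, so the field centred by its own mean converges to $H-\E H$. Case (ii) contains the model in which $x^1_1$ makes its first jump at a rate $r\neq1$ and nothing else is changed.

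\begin{theorem}\label{thm:dense}
Let $\phi_1,\dots,\phi_k$ be test measures with linearly independent images under $\Omega$. The laws of $(H(\phi_1),\dots,H(\phi_k))$ obtained from finite perturbations are weakly dense in the set of probability measures on $\R^k$. Point masses can be approximated using deterministic weights on $S$.
\end{theorem}

In particular, fixing finitely many waiting times can make the fluctuations of any given macroscopic averages as small as one likes.

\subsection*{Organization of the article}
In Section~\ref{s:prelim} we express the model through its jump times, relate them to Wishart matrices, and derive an integration by parts formula involving a backward path. Section~\ref{s:path} shows that this path follows a characteristic. Section~\ref{s:freeze} deduces that the unperturbed field freezes. The three theorems are proved in Section~\ref{s:main}. Sections \ref{s:wishart}--\ref{s:freeze} concern the unperturbed model only.

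\subsection*{Notations}
We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $L$, and $A\asymp B$ if both inequalities hold. The symbol $\eps$ denotes an arbitrarily small positive number. We write $A\prec B$, or $A=O_\prec(B)$, if $\P(|A|>L^\eps B)\le L^{-D}$ for all $\eps,D>0$ and $L$ large. Such a bound holds simultaneously for polynomially many variables. All variables below have polynomially bounded moments, so $\prec$ passes to expectations. Finally, $\mathcal K$ denotes a compact subset of $\cD$.

\section{Preliminaries}\label{s:prelim}

\subsection{Jump times and backward paths}

Let $T_i(a,b)$ be the first time at which $x^a_i\ge b-a$. We set $T_i(a,b)=0$ for $i>a\wedge b$, and $T_0=\infty$. The jump $(i,a,b)$ becomes possible when the particle has made its previous jump and is no longer blocked. It is forced when $x^{a-1}_{i-1}$ arrives at the position of the particle. Hence
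\begin{equation}\label{e:rec}
T_i(a,b)=\min\Big\{T_i(a-1,b)\vee T_i(a,b-1)+E_{(i,a,b)},\ T_{i-1}(a-1,b-1)\Big\},
\end{equation}
and $h(a,b,t)=\#\{i\le a:T_i(a,b)\le t\}$. This exchange of space and time is known; see \cite{WW} and \cite[Appendix B.3]{DF}. Note that \eqref{e:rec} is symmetric in $a$ and $b$.

\begin{lemma}\label{l:Lip}
For every test measure $\phi$, the variable $H_L(\phi)$ is a Lipschitz function of each weight, with a constant $C_\phi$ independent of $L$ and of the site. If $\phi\ge0$, it is non-increasing in each weight.
\end{lemma}
\begin{proof}
Every test measure is a difference of non-negative ones, so assume $\phi\ge0$. Raising a weight by $\delta$ raises each $T_i(a,b)$ by an amount in $[0,\delta]$. The new height therefore lies between $h(a,b,t-\delta)$ and $h(a,b,t)$. Move the time shift onto $f$. This changes $f$ by $O(\delta/L)$ in $L^1(\dd\tau)$, while $0\le h\le a\lesssim L$.
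\end{proof}

The \emph{backward path} from a site records which terms of \eqref{e:rec} are active. If the second term realises the minimum, we say that $(i,a,b)$ is \emph{capped}, and the path moves to $(i-1,a-1,b-1)$. Otherwise the path \emph{uses} the weight of $(i,a,b)$ and moves to whichever of $(i,a-1,b)$ and $(i,a,b-1)$ has the larger value of $T$. The path ends when it uses the weight of a corner site. In the unperturbed model there are almost surely no ties, by Lemma~\ref{l:law} below. The coordinates $a$, $b$ and the value $T$ are non-increasing along the path.

For a rectangle $R=[1,a]\times[1,b]$, let $\partial R$ be the set of sites on its top and right sides. Let $x$ be a site in $\partial R$ or outside $R$. Then $T_x$ is a monotone Lipschitz function of $(T_y)_{y\in\partial R}$ and of the weights outside $R$. If $Y^x$ denotes the first site of the backward path from $x$ that lies in $R$, then almost surely
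\begin{equation}\label{e:der}
\frac{\partial T_x}{\partial T_y}=\mathbf 1_{\{Y^x=y\}},\qquad y\in\partial R .
\end{equation}
All these derivatives vanish if the path ends before reaching $R$.

\subsection{Wishart matrices}\label{s:wishart}

Let $T(a,b)=(T_i(a,b))_{i\ge1}$ and $|\lambda|=\sum_i\lambda_i$. We say that $\lambda'$ \emph{interlaces above} $\lambda$ if $\lambda'_1\ge\lambda_1\ge\lambda'_2\ge\lambda_2\ge\cdots$.

\begin{lemma}\label{l:law}
Consider a down-right lattice path joining the two axes. The non-zero entries of the vectors $T(a,b)$ along it have a density proportional to
\[
\prod_{\rm edges}\mathbf 1_{\{\lambda'\text{ interlaces above }\lambda\}}\,e^{-(|\lambda'|-|\lambda|)/2},
\]
where $\lambda$ sits at the endpoint of the edge closer to the origin and $\lambda'$ at the other one.

In particular, $(T_y)_{y\in\partial R}$ has the law of the squared singular values of the $k\times b$ and $a\times l$ corners of an $a\times b$ matrix $W$ with independent standard complex Gaussian entries.
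\end{lemma}
\begin{proof}
We add one square at a time. Let $\kappa,\lambda,\lambda^*,\nu$ be the vectors at $(a-1,b-1)$, $(a-1,b)$, $(a,b-1)$, $(a,b)$, and let $n=a\wedge b$. For $i<n$ put $l_i=\lambda_{i+1}\vee\lambda^*_{i+1}$ and $r_i=\lambda_i\wedge\lambda^*_i$.

By induction, given the rest of the old path, the $\kappa_i$ are independent with density proportional to $e^{z}$ on $(l_i,r_i)$. By \eqref{e:rec}, $\nu_{i+1}=(l_i+E)\wedge\kappa_i$ with $E$ exponential. Up to a common constant, the capped and uncapped parts of its law have densities
\begin{equation}\label{e:cap}
e^{l_i}\qquad\text{and}\qquad e^{l_i-z}(e^{r_i}-e^z),\qquad z\in(l_i,r_i).
\end{equation}
Their sum is proportional to $e^{-z}$. The same is true of the density of $\nu_1$ on $(\lambda_1\vee\lambda^*_1,\infty)$. So $\nu$ has the claimed conditional law. The marginals of the remaining variables also agree, because $\lambda_1\vee\lambda^*_1+\sum_{i<n}(l_i+r_i)=|\lambda|+|\lambda^*|$.

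For $\partial R$ the density is $e^{-|T(a,b)|}$ times the interlacing constraints on the two sides. For $W$, given the singular values, the spectra of the corners of $WW^*$ and of $W^*W$ are independent and uniform on the two interlacing polytopes \cite{B}. The Laguerre density of the squared singular values is $e^{-|T(a,b)|}$ times the product of the two volumes. Hence the laws coincide.
\end{proof}

Given $R$, we enlarge the probability space so that it carries such a matrix $W$, with corner spectra equal to $(T_y)_{y\in\partial R}$, independent of the weights outside $R$. Let $W_k$ consist of the first $k$ rows of $W$, and set
\[
C_k=W_k^*W_k=\sum_{m\le k}w_mw_m^*,\qquad C=C_a ,
\]
where $w_m\in\mathbb C^b$ are independent standard Gaussian vectors. For a site $y=(i,k,b)$ on the top side, $u_y$ denotes a unit eigenvector of $C_k$ with eigenvalue $T_y$.

We need two standard estimates for $a,b\asymp L$. First, Gaussian concentration gives
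\begin{equation}\label{e:conc}
T_i\prec L,\qquad T_i-\E T_i\prec L^{1/2},\qquad \Big\|\sum_ig(T_i)-\E\sum_ig(T_i)\Big\|_{L^p}\lesssim_p L\|g'\|_\infty .
\end{equation}
Second, for $z\in\HH$ let $s(z)=\Tr(C-z)^{-1}$, and let $m=m_{a,b}(z)$ be the unique solution in $\HH$ of
\begin{equation}\label{e:MP}
z=\frac a{1+m}-\frac bm .
\end{equation}
The local Marchenko--Pastur law \cite[Theorem 2.4]{BEKYY} states that
\begin{equation}\label{e:LL}
s(z)-m(z)\prec\frac1{\Im z}\qquad\text{for } |z|\gtrsim L,\ \ \Im z\ge L^{\eps}.
\end{equation}
The reference covers $|z|\lesssim L$. Larger $z$ follow by Cauchy's formula on a contour at distance of order $L$ from the spectrum. For $(a,b,t)\in L\mathcal K$ and $0<\eta\lesssim L$ we have $1+m(t+i\eta)=\Omega(a,b,t)+O(\eta/L)$.

\subsection{Integration by parts}

Let $\psi$ be smooth and of polynomial growth on $[0,\infty)$. Put $g(x)=x\psi(x)$, and let $T_l$ run over the non-zero entries of $T(a,b)$. Define
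\[
\cS_\psi=\sum_l\Big(g(T_l)-|a-b|\,\psi(T_l)\Big)-\sum_{l,l'}\frac{g(T_l)-g(T_{l'})}{T_l-T_{l'}},
\]
where the diagonal terms are $g'(T_l)$. On the top side of $R$ set $V_\psi(y)=T_y\langle u_y,\psi(C)u_y\rangle$. On the right side use the same formula with $W$ replaced by $W^*$.

\begin{lemma}\label{l:ibp}
Let $F$ be a smooth function, with polynomially bounded derivatives, of finitely many $T_x$ with $x$ in $\partial R$ or outside $R$. Then
\[
\E[\cS_\psi F]=\sum_x\E\big[\partial_xF\;V_\psi(Y^x)\big],
\]
where $V_\psi(Y^x)=0$ if the path from $x$ ends before reaching $R$.
\end{lemma}
\begin{proof}
Integrate by parts in $W$ along the vector field $\frac12W\psi(W^*W)=\frac12\psi(WW^*)W$. It moves $C_k$ with velocity $\frac12(C_k\psi(C)+\psi(C)C_k)$, and hence $T_y$ with velocity $V_\psi(y)$. Its Gaussian divergence is invariant under left and right rotations of $W$, so it is a function of $T(a,b)$. Integration by parts against the Laguerre density identifies this function as $\cS_\psi$. The claim now follows from \eqref{e:der}.
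\end{proof}

This lemma combines two familiar ideas. One is the loop equation of random matrix theory. The other is the representation of covariances by a random path, as in the Helffer--Sj\"ostrand formula and in \cite{BCS}.

\section{The backward path follows the characteristic}\label{s:path}

\begin{proposition}\label{p:path}
Let $x=(i,A,B)$ and $t=\E T_x$, and suppose that $A,B,t\asymp L$. Fix $\delta>0$. With probability $1-O(L^{-1/5+\eps})$, every site $y=(i',a,b)$ with $b\ge\delta B$ on the backward path from $x$ is such that $(a,b,T_y)$ is within $O(L^{9/10})$ of the ray through $(A,B,t)$. On this event the path does not end above row $\delta B$.
\end{proposition}

The idea is to compute the mean position of the path on each row and on each column. A monotone curve cannot have the right mean in both parametrisations unless it is nearly straight. This is the equality case of Young's inequality.

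\begin{proof}
After the path ends, continue it diagonally to the origin and give it the value $T=0$. Let $k_b$ be the column at which it first reaches row $b$, and let $\sigma_b$ be the value of $T$ there. Write $v=b/B$.

\smallskip
\emph{Step 1: two identities.} Take $R=[1,A]\times[1,b]$. We compute $\E[\cS_\psi T_x]$ in two ways.

First we use Lemma~\ref{l:ibp}. For $\psi=1$ it gives $\E\sigma_b$. For $\psi(r)=r$ and $y=(i',k,b)$ we have
\[
V_\psi(y)=T_y\Big(T_y+\sum_{m=k+1}^A|\langle w_m,u_y\rangle|^2\Big)=T_y\big(T_y+A-k+O_\prec(L^{1/2})\big),
\]
because $u_y$ is independent of the $w_m$ with $m>k$. So in this case we get $\E[\sigma_b(\sigma_b+A-k_b)]+O(L^{3/2+\eps})$.

Next, by Lemma~\ref{l:law}, the pair $(T(A,b),T(A,B))$ has the law of the squared singular values of $M\Pi$ and $M$. Here $M$ is an $A\times B$ Gaussian matrix and $\Pi$ projects on the first $b$ coordinates. Put $N=M\Pi M^*$ and integrate by parts along $\frac12\psi(N)M\Pi$. This gives
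\[
\E[\cS_\psi T_x]=\E\langle \mathrm v,N\psi(N)\mathrm v\rangle,
\]
with $\mathrm v$ the $i$-th left singular vector of $M$. Let $\mathrm u$ be the corresponding right singular vector, $T$ the squared singular value, and $K=M^*M$. Then
\[
\langle \mathrm v,N\mathrm v\rangle=T\langle \mathrm u,\Pi \mathrm u\rangle,\qquad \langle \mathrm v,N^2\mathrm v\rangle=T\langle \mathrm u,\Pi K\Pi \mathrm u\rangle .
\]
By unitary invariance we may average $\Pi$ over rotations. This replaces $\Pi$ by $vI$ in the first expression, and $\Pi K\Pi$ in the second by
\[
\frac{b(bB-1)}{B(B^2-1)}\,K+\frac{b(B-b)}{B(B^2-1)}\,(\Tr K)\,I .
\]
Using \eqref{e:conc} and $\E\Tr K=AB$, and comparing the two computations, we obtain
\[
\E\sigma_b=vt,\qquad \E[\sigma_b(\sigma_b+A-k_b)]=v^2t^2+v(1-v)At+O(L^{3/2+\eps}).
\]

Introduce the relative deviations $y=1-k_b/(vA)$ and $q=1-\sigma_b/(vt)$. Both are at most $1$. With $\theta=t/A$, the two identities give
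\[
\E y+\theta\,\E q^2=\E[yq]+O(L^{-1/2+\eps}v^{-2}).
\]
We always have $yq-\frac\theta2q^2\le y^2/(2\theta)$. For $y\in[0,1]$ we also have $yq-\frac\theta2q^2\le(1-c)y$ with $c=\min(\frac12,\frac\theta8)$, as one sees by treating $q\le\frac12$ and $q>\frac12$ separately. Therefore
\begin{equation}\label{e:row}
\E y+\tfrac\theta2\E q^2\le\E\,\Theta(y)+O(L^{-1/2+\eps}v^{-2}),
\end{equation}
where
\[
\Theta(y)=\begin{cases}C_0y^2,&y<0,\\ \min\{C_0y^2,(1-c)y\},&0\le y\le1.\end{cases}
\]
By symmetry the same inequality holds for columns. We choose $c$ and $C_0$ so that they work in both cases.

\smallskip
\emph{Step 2: Young's inequality.} For $v\in(0,1]$ let $U(v)=k_{\lceil vB\rceil}/A$. This function is non-decreasing; let $U^{-1}$ be its generalised inverse. Up to $O(1/L)$, $U^{-1}(u)$ is the rescaled row at which the path first reaches column $\lceil uA\rceil-1$. Thus \eqref{e:row} holds for $y(v)=1-U(v)/v$, and its column version holds for $y'(u)=1-U^{-1}(u)/u$. Rounding only changes the error terms to $O(L^{-1/2+\eps}v^{-3})$ and $O(L^{-1/2+\eps}u^{-3})$.

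Let $\Gamma_+=\{U(v)<u<v\}$ and $\Gamma_-=\{v<u<U(v)\}$ be the two regions between the graph of $U$ and the diagonal. For $p\ge2$ put
\[
I_\pm=\iint_{\Gamma_\pm}|u^p-v^p|\,\dd u\,\dd v .
\]
By Fubini's theorem,
\begin{equation}\label{e:Young}
\int_0^1v^{p+1}y(v)\,\dd v+\int_0^1u^{p+1}y'(u)\,\dd u=I_++I_- .
\end{equation}
Let $\Psi(y)=\int_0^y(1-(1-r)^p)\,\dd r\ge0$. Integrating first along rows or first along columns, we also get
\[
I_\pm=\int_0^1v^{p+1}\Psi(y)\mathbf 1_{\{\pm y>0\}}\,\dd v=\int_0^1u^{p+1}\Psi(y')\mathbf 1_{\{\pm y'<0\}}\,\dd u .
\]

For $y<0$ we have $\Psi(y)\ge py^2/2$. For $y\in[0,1]$ we have $\Psi(y)\ge y-1/p$. Moreover $\Psi(y)\gtrsim_c py^2$ when $0\le y\le 2/(cp)$. We may therefore fix $p$, independent of $L$, so large that
\[
\Theta\le(1-\tfrac c2)\Psi\ \text{ on }[0,1],\qquad \Theta\le\tfrac c4\Psi\ \text{ on }(-\infty,0).
\]
Integrate \eqref{e:row} against $v^{p+1}$ and its column version against $u^{p+1}$, and add. By \eqref{e:Young},
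\[
\E[I_++I_-]+\frac\theta2\int_0^1v^{p+1}\E q^2\,\dd v\le\Big(1-\frac c4\Big)\E[I_++I_-]+O(L^{-1/2+\eps}).
\]
Since $\Psi(y)\gtrsim y^2$ on $(-\infty,1]$, it follows that
\begin{equation}\label{e:sum}
\sum_{b\ge\delta B/2}\E\big[(k_b-vA)^2+(\sigma_b-vt)^2\big]\lesssim L^{5/2+\eps}.
\end{equation}

\smallskip
\emph{Step 3: conclusion.} Suppose that $|k_b-vA|+|\sigma_b-vt|>L^{9/10}$ on $L^{9/10}$ consecutive rows above $\delta B/2$. Then the sum inside the expectation in \eqref{e:sum} is at least of order $L^{27/10}$. This has probability $O(L^{-1/5+\eps})$. Otherwise the path comes within $L^{9/10}$ of the ray in every block of $L^{9/10}$ rows. It also starts close to the ray, by \eqref{e:conc}. Its three coordinates are monotone, so it stays within $O(L^{9/10})$ of the ray in between.
\end{proof}

\section{Freezing of the fluctuation field}\label{s:freeze}

Throughout this section $\eta=L^{9/10}$. For $P=(a,b,t)$ we smooth the height in time:
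\[
h^\eta(P)=\sum_{i\le a\wedge b}\varphi(T_i(a,b)-t),\qquad\varphi(r)=\frac12-\frac1\pi\arctan\frac r\eta .
\]
Up to a deterministic constant, this is the convolution of $h(a,b,\cdot)$ with the Poisson kernel of width $\eta$.

\subsection{A covariance formula}

We first evaluate $V_\psi$ when $\psi$ is a resolvent. The proof moves the spectral parameter along a characteristic, a standard device for resolvents.

\begin{lemma}\label{l:vec}
Let $(a,b,t)\in L\mathcal K$ and $\zeta=t+i\eta'$ with $\eta'\ge\eta$. Put $m=m_{a,b}(\zeta)$ and $\zeta_k=k/(1+m)-b/m$. For a site $y=(i,k,b)$ with $L\lesssim k\le a$,
\[
\langle u_y,(C-\zeta)^{-1}u_y\rangle=\frac1{T_y-\zeta_k}+O_\prec\big(L^{1/2}\eta'^{-2}+L^{3/2}\eta'^{-3}\big).
\]
\end{lemma}
\begin{proof}
Let $\gamma=1/(1+m)$, so that $\zeta_{n+1}=\zeta_n+\gamma$ and $\zeta_a=\zeta$. For $k\le n\le a$ we have $|\gamma|\lesssim1$, $\Im\zeta_n\ge\eta'$ and $|\zeta_n|\gtrsim L$. By \eqref{e:MP}, $m_{n,b}(\zeta_n)=m$.

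Write $u=u_y$, $w=w_{n+1}$, $G_n=(C_n-\zeta_n)^{-1}$ and $G=(C_n-\zeta_{n+1})^{-1}$. Then
\[
G=G_n+\gamma G^2+O(\eta'^{-3}),\qquad G_{n+1}=G-\frac{Gww^*G}{1+w^*Gw}.
\]
The vector $w$ is independent of $G$ and $u$. Concentration of Gaussian quadratic forms and \eqref{e:LL} give $w^*Gw=m+O_\prec(L^{1/2}/\eta')$. Hence
\[
\langle u,(G_{n+1}-G_n)u\rangle=\gamma\big(\langle u,G^2u\rangle-\langle u,Gw\rangle\langle w,Gu\rangle\big)+O_\prec(L^{1/2}\eta'^{-3}).
\]
The first term is a martingale difference of size $O_\prec(\eta'^{-2})$. Sum over $k\le n<a$, apply Burkholder's inequality, and use $\langle u,G_ku\rangle=1/(T_y-\zeta_k)$.
\end{proof}

For a site $y=(i,a',b')$ we write $\Omega_y=\Omega(a',b',T_y)$ whenever this is defined.

\begin{lemma}\label{l:cov}
Let $P=(a,b,t)\in L\mathcal K$ and $R=[1,a]\times[1,b]$. There is a random function $\mathcal U$ on $\partial R$, with $\mathcal U\prec1$, such that for $F$ as in Lemma~\ref{l:ibp},
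\[
\Cov(h^\eta(P),F)=-\sum_x\E\big[\partial_xF\;\mathcal U(Y^x)\big]+O(L^\eps\eta^{-1}\|F\|_{L^2}).
\]
If $y=(i,a',b')$ and $(a',b',T_y)$ lies in $L\mathcal K'$, for a fixed compact set $\mathcal K'\subset\cD$, then
\begin{equation}\label{e:U}
\mathcal U(y)=\frac{\cG(\Omega^*,\Omega_y)}{\Im\Omega_y}+O_\prec(L^{-3/10}).
\end{equation}
Here $\Omega^*=\Omega(P)+O(\eta/L)$ is deterministic and depends only on the side of $R$ containing $y$.
\end{lemma}
\begin{proof}
Let $z=t+i\eta$. We have $\Im\log(T-z)=-\pi\varphi(T-t)$. Hence, up to a deterministic constant,
\[
h^\eta(P)=-\frac1\pi\Im\int_z^{z+i\infty}(s-m)(\zeta)\,\dd\zeta .
\]
For $\psi_\zeta(r)=1/(r-\zeta)$, a direct computation gives
\[
\cS_{\psi_\zeta}=\zeta s^2+(\zeta+b-a)s+b=\rho\,(s-m)+\zeta(s-m)^2,
\]
where $\rho=2\zeta m+\zeta+b-a$. The second equality is \eqref{e:MP}. Since $\rho^2=(\zeta-a-b)^2-4ab$, we have $|\rho|\asymp|\zeta|$ on the line of integration.

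Solve for $s-m$ and apply Lemma~\ref{l:ibp} to $F-\E F$. By \eqref{e:LL}, the quadratic term contributes $O(L^\eps\eta^{-1}\|F\|_{L^2})$. This proves the covariance formula with
\[
\mathcal U(y)=\frac1\pi\Im\int_z^{z+i\infty}V_{\psi_\zeta}(y)\,\frac{\dd\zeta}{\rho}.
\]
The bound $|V_{\psi_\zeta}(y)|\le T_y/\Im\zeta$ gives $\mathcal U\prec1$.

Now let $y=(i,k,b)$ be on the top side. By Lemma~\ref{l:vec} we may replace $V_{\psi_\zeta}(y)$ by $T_y/(T_y-\zeta_k)$, at a total cost $O_\prec(L^{1/2}\eta^{-1}+L^{3/2}\eta^{-2})=O_\prec(L^{-3/10})$. With $m_y=\Omega_y-1$,
\[
\frac{T_y}{T_y-\zeta_k}=\frac{m(1+m)}{(m-m_y)(m-\bar m_y)},\qquad\frac{\dd\zeta}\rho=-\frac{\dd m}{m(1+m)} .
\]
The second identity follows by differentiating $\zeta m^2+(\zeta+b-a)m+b=0$. Since $m\to0$ as $\zeta\to i\infty$, the main term of $\mathcal U(y)$ is
\[
\frac1\pi\Im\int_0^{m(z)}\frac{\dd m}{(m-m_y)(m-\bar m_y)}=\frac{\cG(m(z),m_y)}{\Im m_y}.
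\]
This is \eqref{e:U} with $\Omega^*=1+m(z)$. For the right side we exchange $a$ and $b$. This acts on $\Omega$ by $\Omega\mapsto1-\bar\Omega$, which preserves $\cG$ and $\Im\Omega$.
\end{proof}

\subsection{Convergence of the unperturbed field}

\begin{proposition}\label{p:moments}
Let $P_j=(a_j,b_j,t_j)\in L\mathcal K$ for $1\le j\le n$. Put $\Omega_j=\Omega(P_j)$ and $X_j=\sqrt\pi\,(h^\eta(P_j)-\E h^\eta(P_j))$. Then $X_j\prec1$. If $|\Omega_j-\Omega_l|\ge L^{-1/100}$ for all $j\ne l$, then
\[
\E[X_1\cdots X_n]=\sum_{\rm pairings}\ \prod_{\{j,l\}}\cG(\Omega_j,\Omega_l)+O(L^{-1/30}).
\]
\end{proposition}
\begin{proof}
The bound $X_j\prec1$ follows from \eqref{e:conc} and \eqref{e:LL}, applied to the integral representation of $h^\eta$. Relabel the points so that $a_n+b_n$ is minimal. The other points then lie on $\partial R$ or outside $R=[1,a_n]\times[1,b_n]$. Apply Lemma~\ref{l:cov} with $F=X_1\cdots X_{n-1}$:
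\[
\E[X_1\cdots X_n]=\pi\sum_{j<n}\E\Big[\sum_i\big|\varphi'(T_i(a_j,b_j)-t_j)\big|\;\mathcal U(Y^{(i,a_j,b_j)})\prod_{l\ne j,n}X_l\Big]+O(L^{-1/2}).
\]
By \eqref{e:LL},
\[
\sum_i|\varphi'(T_i(a_j,b_j)-t_j)|=\frac1\pi\Im\Omega_j+O_\prec(L^{-1/10}).
\]

Consider first the indices with $|\E T_i(a_j,b_j)-t_j|>L^{19/20}$. By \eqref{e:conc} and \eqref{e:LL}, they contribute $O_\prec(L^{-1/20})$ to this sum. Indeed, for them $|\varphi'|$ is at most $O(L^{-1/20})$ times the Poisson kernel of width $L^{19/20}$.

For each remaining index we apply Proposition~\ref{p:path}. With probability $1-O(L^{-1/5+\eps})$, the path enters $R$ at a site $y$ at distance of order $L$ from the origin, with $\Omega_y=\Omega_j+O(L^{-1/20})$. On this event \eqref{e:U} gives
\[
\mathcal U(y)=\frac{\cG(\Omega_n,\Omega_j)}{\Im\Omega_j}+O_\prec(L^{-1/25}).
\]
On the complementary event we use $\mathcal U\prec1$, $X_l\prec 1$ and $|\varphi'|\le1/\eta$. There are $O_\prec(L^{19/20})$ remaining indices, so these events contribute $O(L^{1/20-1/5+\eps})$ in total. We obtain
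\[
\E[X_1\cdots X_n]=\sum_{j<n}\cG(\Omega_n,\Omega_j)\,\E\prod_{l\ne j,n}X_l+O(L^{-1/25+\eps}),
\]
and the claim follows by induction on $n$.
\end{proof}

\begin{corollary}\label{c:freeze}
In the unperturbed model, $H_L(\phi)$ converges in $L^2$ for every test measure $\phi$. The limits form a centred Gaussian family with covariance $\iint\cG\,\dd\Omega_*\phi\,\dd\Omega_*\phi'$.
\end{corollary}
\begin{proof}
Replacing $h$ by $h^\eta$ in $H_L(\phi)$ amounts to convolving $f$, in the variable $\tau$, with a Poisson kernel of width $\eta/L$. This changes $f$ by $O(\eta/L)$ in the supremum norm. By \eqref{e:conc}, the centred variable $H_L(\phi)$ changes by $O(\eta/L)$ in every $L^p$.

Now integrate Proposition~\ref{p:moments} against $\phi_1\otimes\dots\otimes\phi_n$. For fixed $(\alpha,\beta)$, the map $\tau\mapsto\Omega$ is injective with non-vanishing derivative. Hence the set where two of the $\Omega_j$ are closer than $L^{-1/100}$ has measure $O(L^{-1/100})$. On that set we use $X_j\prec1$. It follows that the joint moments of the $H_L(\phi_j)$ equal those of the claimed Gaussian family, up to $O(L^{-1/200})$.

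For $\lambda\in[1,2]$ we have $H_{\lambda L}(\phi)=H_L(\phi^\lambda)$, where $\phi^\lambda$ is the image of $\phi$ under dilation by $\lambda$. Since $\Omega_*\phi^\lambda=\Omega_*\phi$, the second moments give
\[
\E\big(H_{\lambda L}(\phi)-H_L(\phi)\big)^2\lesssim L^{-1/200},
\]
uniformly in $\lambda$. Summing over dyadic scales shows that $H_L(\phi)$ is Cauchy in $L^2$.
\end{proof}

\section{The perturbed models}\label{s:main}

\subsection{Proof of Theorem~\ref{thm:limit}}

Fix a finite set $S$ and a test measure $\phi$. For $\mathbf s\in[0,\infty)^S$, let $X_L(\mathbf s)$ be the value of $H_L(\phi)$ when the weights on $S$ equal $\mathbf s$. It is a function of the remaining weights. Let $\mathbf E$ be the vector of the original exponential weights on $S$. Write $|\cdot|$ for the $\ell^1$ norm on $\R^S$.

For every $\delta>0$, the event $\{|\mathbf E-\mathbf s|\le\delta\}$ has probability $p>0$. By Lemma~\ref{l:Lip},
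\[
\|X_L(\mathbf s)-X_{L'}(\mathbf s)\|_{L^2}\le2C_\phi\delta+p^{-1/2}\|X_L(\mathbf E)-X_{L'}(\mathbf E)\|_{L^2}.
\]
By Corollary~\ref{c:freeze}, $X_L(\mathbf s)$ therefore converges in $L^2$ to a limit $X(\mathbf s)$, for \emph{every} $\mathbf s$. We may choose a version of $X$ that is $C_\phi$-Lipschitz in $\mathbf s$, and non-increasing if $\phi\ge0$.

If $\Omega_*\phi=\Omega_*\phi'$, the two limits agree for almost every $\mathbf s$ by Corollary~\ref{c:freeze}. By continuity they agree for all $\mathbf s$. For a random vector $\mathbf E'$ of weights on $S$, conditioning on $\mathbf E'$ shows that $H_L(\phi)\to X(\mathbf E')$ in probability. The convergence is in $L^2$ if $\mathbf E'$ is square integrable. \qed

\subsection{Corner jumps are never forgotten}

From now on $\phi\ge0$ is non-zero, and $X=H(\phi)$ is the limit in the unperturbed model. Since $\cG>0$, it is a centred Gaussian variable with variance $\varsigma^2>0$.

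\begin{lemma}\label{l:layers}
For no $K\ge0$ is $X$ a function of the weights in the layers $i\le K$.
\end{lemma}
\begin{proof}
Set all weights in these layers to $+\infty$. This increases all jump times. By \eqref{e:rec}, the new value of $T_{i+K}(a+K,b+K)$ is $\tilde T_i(a,b)$. Here $\tilde T$ is a copy of the unperturbed model, driven by the weights $E_{(i+K,a+K,b+K)}$.

Let $\tilde h$ be its height function. Counting the jump times that exceed $t$ gives $h(a,b,t)\ge\tilde h(a-K,b-K,t)$ for $a,b>K$. By interlacing, the right-hand side is at least $\tilde h(a,b,t)-K$. Letting $L\to\infty$,
\[
X\ge\tilde X-\sqrt\pi\,K\,\phi(\cD)\qquad\text{almost surely}.
\]
The variable $\tilde X$ is a non-degenerate Gaussian, independent of the first $K$ layers. If $X$ were a function of those layers, it would be independent of $\tilde X$. The inequality would then be impossible, since $\tilde X$ is unbounded above.
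\end{proof}

\begin{proposition}\label{p:influence}
For every corner site $e=(j,j,j)$, the function $g(r)=\E[X\mid E_e=r]$ is Lipschitz, non-increasing and not constant.
\end{proposition}
\begin{proof}
Only the last assertion needs proof. Let $\mathcal F_n$ be generated by the weights in $R=[1,n]^2$, and let $T^\partial=(T_y)_{y\in\partial R}$. The argument of Lemma~\ref{l:Lip} applies equally to changes of $T^\partial$. Hence
\[
\E[X\mid\mathcal F_n]=\Phi_n(T^\partial)
\]
for a Lipschitz function $\Phi_n$ on the convex interlacing polytope, with $\partial_y\Phi_n\le0$ for all $y$. By Lemma~\ref{l:law}, $T^\partial$ has a positive density on this polytope.

The jump times in layers $i<j$ depend only on the weights in those layers. Also $\E[X\mid\mathcal F_n]\to X$. So Lemma~\ref{l:layers} provides $n$ and a site $y\in\partial R$, in a layer $i\ge j$, such that $\P(\partial_y\Phi_n(T^\partial)<0)>0$. The chain rule gives
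\[
\E g'(E_e)=\sum_{y'\in\partial R}\E\big[\partial_{y'}\Phi_n(T^\partial)\,\mathbf 1_{\{\text{the path from $y'$ uses }e\}}\big],
\]
and every term is non-positive. It therefore suffices to show that, given $T^\partial$, the path from $y$ uses $e$ with positive probability.

Remove the squares of $R$ one at a time, each time at an outer corner of the current down-right path. At each step reveal the new vector of jump times, and which sites of the removed square are capped. Everything revealed before a given step is a function of the values on the current path and of the weights in the squares already removed. Those weights are independent of the weights in the remaining squares.

So the conditional probability that a site in a layer $i\ge2$ of the next square is capped is given by the ratio of the two densities in \eqref{e:cap}. Both are positive, so this probability lies strictly between $0$ and $1$. Sites in the first layer are never capped.

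Hence, with positive conditional probability, the first $i-j$ sites of the path from $y$ are capped and none of the later ones is. Such a path descends to layer $j$, stays there, and ends by using $(j,j,j)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nonGauss}}

Let $\mathbf E'$ be the perturbed weights on $S$, and let $X'=X(\mathbf E')$. The unperturbed limit is $X=X(\mathbf E)$.

\smallskip
\emph{The mean moves.} In case (i) we have $\mathbf E'=0$. The set $S$ contains a corner site $e$, namely the first of the jumps. By monotonicity and Proposition~\ref{p:influence},
\[
\E X'\ge g(0)>\E g(E_e)=\E X=0 .
\]
In case (ii), suppose that the rates are increased, and let $\lambda>1$ be the new rate at a corner site $e\in S$. Then
\[
\E X'\ge\E g(E'_e)=\int_0^\infty(-g'(r))\,(e^{-r}-e^{-\lambda r})\,\dd r>0 .
\]
If the rates are decreased, all inequalities are reversed. In every case $\E X'\ne0$.

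\smallskip
\emph{The upper tail does not move.} Fix $\delta>0$. The events $\{|\mathbf E|\le\delta\}$ and $\{|\mathbf E'|\le\delta\}$ both have probability at least some $p_\delta>0$. They are independent of $X(0)$. We have $X(\mathbf s)\le X(0)$ for all $\mathbf s$, and $X(\mathbf s)\ge X(0)-C_\phi\delta$ if $|\mathbf s|\le\delta$. Therefore, for all $x\in\R$,
\[
\P(X'>x)\ge p_\delta\,\P(X(0)>x+C_\phi\delta)\ge p_\delta\,\P(X>x+C_\phi\delta).
\]
The same holds with $X$ and $X'$ exchanged. Thus
\begin{equation}\label{e:tails}
p_\delta\,\P(X>x+C_\phi\delta)\le\P(X'>x)\le p_\delta^{-1}\,\P(X>x-C_\phi\delta).
\end{equation}

Suppose that $X'$ is Gaussian, with mean $\mathfrak m$ and variance $\varsigma'^2$. Take logarithms in \eqref{e:tails} and let $x\to\infty$. The terms of order $x^2$ force $\varsigma'=\varsigma$. The terms of order $x$ then force $|\mathfrak m|\le C_\phi\delta$. Since $\delta$ is arbitrary, $\mathfrak m=0$. This contradicts $\E X'\neq0$. \qed

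\begin{remark}
The proof describes how Gaussianity fails. To produce a very large upward fluctuation, the system may as well make its first jumps at once, and then it no longer matters which rates they had. Typical fluctuations, on the other hand, do feel the perturbation. The argument does not tell which cumulant of order three or higher is non-zero.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:dense}}

Let $\mathbf X=(H(\phi_1),\dots,H(\phi_k))$ in the unperturbed model. Since $\cG$ is strictly positive definite, $\mathbf X$ is a non-degenerate Gaussian vector. Let $S_n$ be the set of sites in $[1,n]^2$, and let $\mathbf X(\mathbf s)$ be the limit when the weights on $S_n$ equal $\mathbf s$. The conditional law of $\mathbf X$ given $\mathcal F_n$ is the law of $\mathbf X(\mathbf s)$, evaluated at the actual weights.

By Corollary~\ref{c:freeze}, $\mathbf X$ is a function of the weights. So $\E[\mathbf X\mid\mathcal F_n]\to\mathbf X$ in $L^2$, and the conditional variances tend to zero in $L^1$.

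Fix $\mathbf x\in\R^k$ and $\delta>0$. Since $\P(|\mathbf X-\mathbf x|<\delta)>0$, for all large $n$ there is $\mathbf s\in[0,\infty)^{S_n}$ such that
\[
|\E\mathbf X(\mathbf s)-\mathbf x|<2\delta,\qquad\E|\mathbf X(\mathbf s)-\E\mathbf X(\mathbf s)|^2<\delta^2 .
\]
This approximates the point mass at $\mathbf x$ using deterministic weights. For a finitely supported law, take the same $n$ for all atoms and choose $\mathbf s$ at random among the corresponding vectors. Finitely supported laws are weakly dense, which completes the proof. \qed

\end{document}
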